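\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\ff}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sos}[2]{\Sigma_{#1}{#2}^2}
\newcommand{\Hc}{\mathsf H}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{qu}[equation]{Question}

\title{The growth of the Pythagoras number under field extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{11E81, 12D15, 14P25}
\keywords{Pythagoras number, level, rational function field, real place, Stiefel--Whitney class}

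\begin{abstract}
We show that adjoining one variable to a real field can raise its Pythagoras number by an arbitrarily large amount, and even multiply it by more than $4/3$. No increase by more than $2$ was known. We also show that the level of a nonreal finite extension of a real field $K$ is at most twice the Pythagoras number of $K$. The two results meet when $3\cdot 2^{k-1}\leq n<2^{k+1}$: the largest level of a nonreal finite extension of a real field of Pythagoras number $n$ is then exactly $2^{k+1}$. The proofs use the topology of real places. As a further application, $2n$ squares suffice for a rational function that is regular and strictly positive on $\pp^1(\rr)^n$.
\end{abstract}

\maketitle

\section{Introduction}

Artin's solution of Hilbert's 17th Problem says nothing about the number of squares needed to write a nonnegative polynomial. The first general answers came in the 1960s. Cassels \cite{Cas64} showed that $1+X_1^2+\dots+X_n^2$ needs $n+1$ squares in $\rr(X_1,\dots,X_n)$, and Pfister \cite{Pfi67} showed that $2^n$ squares always suffice there.

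For a field $K$, the \emph{Pythagoras number} $p(K)$ is the least $n$ such that all sums of squares in $K$ are sums of $n$ squares. The \emph{level} $s(K)$ is the least $n$ such that $-1$ is a sum of $n$ squares. Either may be infinite, and $K$ is \emph{real} if $s(K)=\infty$. Hoffmann \cite{Hof99} realised every positive integer as the Pythagoras number of a real field. How these numbers change under field extensions is much less understood. The basic problem goes back to Lam \cite[p.~334]{Lam73}.

\begin{qu}\label{Q}
How large can $p(K(X))$ be, for a given value of $p(K)$?
\end{qu}

Becher, Daans, Grimm, Manzano Flores and Zaninelli \cite{BDGMZ} take this problem as their point of departure, and obtain bounds for function fields over henselian and hereditarily pythagorean fields. They record that it is open from both sides. No upper bound for $p(K(X))$ in terms of $p(K)$ was available \cite[Question~1.1]{BDGMZ}, and no field with $p(K(X))>p(K)+2$ had been found \cite[Remark~2.5]{BDGMZ}. The difference $2$ occurs for $K=\rr(Y)$, by \cite{CEP71}.

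Our main result is that no additive bound holds. For a positive integer $n$, let $\delta(n)$ be the distance from $n$ to the nearest power of $2$.

\begin{thm}[Section~\ref{S:construction}]\label{T:lower}
Let $n$ be a positive integer which is not a power of $2$. There exist a real field $K$ with $p(K)=n$ and a finite real extension $F/K$ such that
\[p(K(X))\;\geq\; p(F)\;\geq\; n+\delta(n).\]
If $3\cdot 2^{k-1}\leq n<2^{k+1}$ for some $k\geq 1$, then moreover $F$ has a quadratic extension of level $2^{k+1}$, and $p(K(X))>2^{k+1}$.
\end{thm}

For instance, there is a real field with $p(K)=6$ and $p(K(X))\geq 9$. Taking $n=3\cdot 2^{k-1}$ gives fields of arbitrarily large Pythagoras number with $p(K(X))>\frac43\,p(K)$.

To see how far these examples are from being extremal, we prove an upper bound.

\begin{thm}[Section~\ref{S:upper}]\label{T:upper}
Let $K$ be a real field. Then $s(L)\leq 2p(K)$ for every nonreal finite extension $L/K$. Hence $p(K(X))\leq 4p(K)$.
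\end{thm}

Levels are powers of $2$, so on the upper half of each dyadic interval the two theorems leave no gap.

\begin{cor}[Section~\ref{S:upper}]\label{C:exact}
Let $k\geq 1$ and $3\cdot 2^{k-1}\leq n<2^{k+1}$, and let $K$ range over the real fields with $p(K)=n$.
\begin{enumerate}[$(a)$]
\item The largest level of a nonreal finite extension of such a field is $2^{k+1}$.
\item The smallest power of $2$ which bounds all the numbers $p(K(X))$ is $2^{k+2}$.
\end{enumerate}
\end{cor}

We do not determine the exact maximum of $p(K(X))$, nor the largest level for the other values of $n$; see Section~\ref{S:questions}.

The fields in Theorem~\ref{T:lower} are towers of function fields of quadrics, following Merkurjev \cite{Mer91} and Hoffmann \cite{Hof99}. Hoffmann keeps a quadratic form anisotropic along his tower by using quadrics of at least the same dimension. We have to protect a form of up to about twice their dimension, so a different reason for anisotropy is needed. It comes from Stiefel--Whitney classes on the real points of projective models. The quadrics become sphere bundles there, and sphere bundles do not change cohomology in low degrees. The use of such classes for sums of squares goes back to Stiefel and Hopf \cite{Hop41}, and topological lower bounds for levels of rings to Dai, Lam and Peng \cite{DLP80}.

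The upper bound comes from the same topology. The space of real places of $K$ has dimension at most $p(K)$ (Proposition~\ref{P:dim}). This gives a continuous solution to the problem, and a norm computation (Lemma~\ref{L:norm}) turns it into an algebraic one. That computation is a case of the norm principles of Scharlau and Knebusch, combined with Stone--Weierstrass approximation in the spirit of Mah\'e \cite{Mah82}. The dimension of spaces of real places was studied for some rational function fields in \cite{BKKMP}.

The norm lemma also gives a version of the Fej\'er--Riesz theorem in several variables.

\begin{thm}[Section~\ref{S:torus}]\label{T:torus}
Let $n\geq 1$ and let $f\in\rr(X_1,\dots,X_n)$ be regular and strictly positive at every point of $\pp^1(\rr)^n$. Then $f$ is a sum of $2n$ squares in $\rr(X_1,\dots,X_n)$.
\end{thm}

Fix even bounds on the degrees in the separate variables. After division by suitable powers of the $1+X_j^2$, Theorem~\ref{T:torus} covers all polynomials in the interior of the corresponding cone of nonnegative polynomials. For improvements of Pfister's bound for polynomials of low degree, see \cite{BW24}.

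\section{Preliminaries}

All fields have characteristic $0$. We write $\sos{n}{F}$ for the set of sums of $n$ squares in a field $F$. For $u,v\in F^n$ we write $u\cdot v$ for the standard scalar product, and $|v|^2=v\cdot v$. The function field of the projective quadric defined by a quadratic form $q$ over $F$ is denoted by $F(q)$.

We use Witt's cancellation and extension theorems and the following standard facts; see \cite[Chaps.~IX--XI]{Lam05}.

\begin{prop}\label{P:facts}
Let $\pi$ be a Pfister form over $F$.
\begin{enumerate}[$(a)$]
\item The nonzero values of $\pi$ form a group. The level of a nonreal field is a power of $2$.
\item Let $q$ be a form of dimension at least $2$ which represents $1$ and is not a hyperbolic plane. If $\pi$ is anisotropic over $F$ and isotropic over $F(q)$, then $q$ is a subform of $\pi$.
\item Let $g\in F[X]$ be monic and irreducible. If $\pi$ is isotropic over $F[X]/(g)$, then $\pi$ represents $g$ over $F(X)$.
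\item If $\pi$ represents $g\in F[X]$ over $F(X)$ and $g(0)\neq 0$, then $\pi$ represents $g(0)$ over $F$.
\end{enumerate}
\end{prop}

\begin{thm}[{Pfister; see \cite[Theorem~2.4]{BDGMZ}}]\label{T:Pfister}
Let $K$ be real and $j\geq 0$. Then $p(K(X))\leq 2^{j+1}$ if and only if $s(L)\leq 2^j$ for all nonreal finite extensions $L/K$.
\end{thm}

Every finite extension $F/K$ is the residue field of a valuation on $K(X)$. Hence $p(F)\leq p(K(X))$, by \cite[Prop.~2.2]{BDGMZ}.

\section{The cohomology class of a sum of squares}

Cohomology is taken with coefficients in $\ff_2$. In this section $F$ is a real field which is finitely generated over $\rr$. A \emph{model} of $F$ is a smooth projective integral $\rr$-variety $V$ with function field $F$. Then $V(\rr)$ is a nonempty compact manifold, in which the real points of any nonempty Zariski open set are dense. By resolution of singularities the models form a directed system. We set
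\[\Hc^*(F)=\varinjlim_V H^*(V(\rr)).\]
This graded ring is functorial for $\rr$-homomorphisms between such fields.

A morphism of models $\varphi:V'\to V$ has degree $1$ modulo $2$ over each component of $V(\rr)$. Its Gysin map therefore satisfies $\varphi_*(\varphi^*\alpha\cdot\beta)=\alpha\cdot\varphi_*\beta$ and $\varphi_*\varphi^*=\mathrm{id}$. Thus $H^*(V(\rr))$ is a subring of $\Hc^*(F)$, and the Gysin maps combine to an $H^*(V(\rr))$-linear graded retraction
\[\varrho_V:\Hc^*(F)\longrightarrow H^*(V(\rr)).\]

A nonzero vector $v\in F^n$ defines a morphism $V\to\pp^{n-1}$ on a suitable model $V$. Let $\ell_v\subseteq V(\rr)\times\rr^n$ be the pull-back of the tautological line bundle. At a general point, $\ell_v$ is the line spanned by $v$.

\begin{lem}\label{L:lambda}
The class $w_1(\ell_v)\in\Hc^1(F)$ depends only on $c=|v|^2$. Denoting it by $\lambda(c)$, we have $\lambda(cc')=\lambda(c)+\lambda(c')$, and $\lambda(c)^n=0$ if $c\in\sos{n}{F}$.
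\end{lem}

\begin{proof}
The coordinates of $v$ generate an invertible fractional ideal sheaf $\mathcal I_v$ on $V$, whose real line bundle is dual to $\ell_v$. If $e$ generates $\mathcal I_v$ at a real point, then $c/e^2$ is a sum of squares of regular functions which do not all vanish there. So it is a unit at that point. Let $v'$ be another vector with $|v'|^2=c$. We pass to a common model and take a local generator $e'$ of $\mathcal I_{v'}$. Then $(e/e')^2$ is a unit, and so is $e/e'$, because $V$ is normal. Hence $\mathcal I_v$ and $\mathcal I_{v'}$ agree near $V(\rr)$.

The formula for $\lambda(cc')$ follows from $\ell_{v\otimes v'}\simeq\ell_v\otimes\ell_{v'}$. The last claim follows from $H^n(\pp^{n-1}(\rr))=0$.
\end{proof}

The next statement is the obstruction on which the construction rests.

\begin{prop}\label{P:obstruction}
Let $R$ be a power of $2$ and $1\leq r,t\leq R$. Let $c,d\in F^\times$ be sums of squares, and set
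\[E=F(Y_1,\dots,Y_{t-1})\Big(\sqrt{-(d+Y_1^2+\dots+Y_{t-1}^2)}\Big).\]
If $-c\in\sos{r}{E}$, then
\[\lambda(d)^{R-t}\,\big(\lambda(d)+\lambda(c)\big)^r=0\quad\mbox{in }\Hc^*(F).\]
\end{prop}

\begin{proof}
Put $a=\lambda(d)$ and $b=\lambda(c)$.

Suppose first that $t=1$. There are $u,v\in F^r\subseteq F^R$ with $|u+\sqrt{-d}\,v|^2=-c$, that is,
\[u\cdot v=0\qquad\mbox{and}\qquad d\,|v|^2=|u|^2+c.\]
As $F$ is real, $v\neq 0$. Write $c=|f|^2$ with $f\in F^m$, and let $z=(u,f)\in F^{R+m}$. Put $\mu=\lambda(|v|^2)$. By Lemma~\ref{L:lambda}, $\mu^r=0$ and $w_1(\ell_z)=\mu+a$.

Take a model on which $\ell_v$, $\ell_f$ and $\ell_z$ are defined, and let $\ell_v^\perp$ be the orthogonal complement of $\ell_v$ in the trivial bundle of rank $R$. The inclusion $\ell_z\subseteq\ell_v^\perp\oplus\ell_f$ holds at general real points, hence everywhere by continuity. So the bundle $\mathrm{Hom}(\ell_z,\ell_v^\perp\oplus\ell_f)$ of rank $R$ has a nowhere vanishing section, and its top Stiefel--Whitney class is zero. Since $w_i(\ell_v^\perp)=\mu^i$, this class is
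\[(\mu+a+b)\sum_{i=0}^{R-1}\mu^i(\mu+a)^{R-1-i}=(\mu+a+b)\,a^{R-1}.\]
Here we used that all the binomial coefficients $\binom{R-1}{i}$ are odd. Thus $a^{R-1}(a+b)=a^{R-1}\mu$, and therefore $a^{R-1}(a+b)^r=a^{R-1}\mu^r=0$.

For general $t$, let $a'=\lambda(d+Y_1^2+\dots+Y_{t-1}^2)$. By the first case, $a'^{\,R-1}(a'+b)^r=0$ in $\Hc^*(F(Y_1,\dots,Y_{t-1}))$. Write $d=|g|^2$, and choose a model $V$ of $F$ on which $\ell_g$ and $\ell_f$ are defined. The bundle $P\to V$ of lines in $\mathcal I_g^{-1}\oplus\mathcal O_V^{t-1}$ is a model of $F(Y_1,\dots,Y_{t-1})$. Its tautological bundle is spanned generically by $(g,Y_1,\dots,Y_{t-1})$, so it has class $a'$. By the projective bundle theorem, $H^*(P(\rr))$ is free over $H^*(V(\rr))$ with basis $1,a',\dots,a'^{\,t-1}$, and $a'^{\,t}=a\,a'^{\,t-1}$. Hence
\[0=a'^{\,R-1}(a'+b)^r=a'^{\,t-1}\cdot a^{R-t}(a+b)^r,\]
which gives the claim.
\end{proof}

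For a sum of squares $c\in F^\times$, we now consider the form $n\times\la1\ra\perp\la-c\ra$. Passing to its function field makes $c$ a sum of $n$ squares.

\begin{lem}\label{L:sphere}
Let $n\geq 2$ and let $c\in F^\times$ be a sum of squares. Then the field $F'=F(n\times\la1\ra\perp\la-c\ra)$ is real. Every model of $F$ is dominated by a model $V$ for which there is a model $W$ of $F'$, with a morphism $W\to V$ inducing $F\subseteq F'$, such that
\[H^j(V(\rr))\longrightarrow H^j(W(\rr))\]
is bijective for $j\leq n-2$ and injective for $j=n-1$.
\end{lem}

\begin{proof}
Write $c=|f|^2$ and choose $V$ such that $f$ defines a morphism to projective space. Let $\mathcal L$ be the pull-back of $\mathcal O(1)$. Then $c$ defines a section of $\mathcal L^2$ without real zeros. The equation $y_1^2+\dots+y_n^2=cz^2$ defines an integral quadric bundle in the bundle of lines in $\mathcal L^{\oplus n}\oplus\mathcal O_V$, and its function field is $F'$. It is smooth at its real points, and these form the sphere bundle of $\mathcal L(\rr)^{\oplus n}$ over $V(\rr)$. Let $W$ be a resolution which is an isomorphism over the smooth locus. Then $W(\rr)\to V(\rr)$ is an $S^{n-1}$-bundle. In particular $F'$ is real, and the Gysin sequence gives the statement.
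\end{proof}

\section{Fields whose Pythagoras number grows}\label{S:construction}

Fix $n$ and $k\geq1$ with $2^k<n<2^{k+1}$. Set $N=2^{k+1}$ and $r=N-n$, and
\[(R,t)=\begin{cases}(2^{k-1},\,1)&\mbox{if }n\geq 3\cdot2^{k-1},\\ (2^k,\;3\cdot 2^k-2n+1)&\mbox{otherwise.}\end{cases}\]
Put $e=R-t+r$. In both cases one checks directly that
\begin{equation}\label{E:numbers}
1\leq r,t\leq R,\qquad 1\leq e\leq n-1,\qquad N-t+1=n+\delta(n).
\end{equation}

Let $F_0=\rr(X_{ij}\mid 1\leq i\leq n,\ 1\leq j\leq N)$ and
\[d_i=1+X_{i1}^2+\dots+X_{iN}^2\qquad(1\leq i\leq n).\]
Let $\gamma$ be the automorphism of $F_0$ which permutes the index $i$ cyclically, and let $K_0$ be its fixed field. We will shorten all sums of squares of $K_0$ while keeping $d_1$ long.

For a nonzero sum of squares $c$ we abbreviate $q_c=n\times\la1\ra\perp\la-c\ra$. We call an extension of $K_0$ \emph{admissible} if it is reached from $K_0$ by finitely many steps of the form $K\subseteq K(q_c)$, where $c\in K^\times$ is a sum of squares in $K$.

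An admissible extension $K/K_0$ is regular. So $F_K=K\otimes_{K_0}F_0$ is a field of degree $n$ over $K$, and $\gamma$ extends to a $K$-automorphism of it. If $K'=K(q_c)$, then $F_{K'}=F_K(q_c)$. Hence $F_K$ is real, by Lemma~\ref{L:sphere}. Put $a_i=\lambda(d_i)\in\Hc^1(F_K)$.

\begin{prop}\label{P:retraction}
Let $K$ be admissible. There is a degree-preserving linear map
\[\varrho:\bigoplus_{j<n}\Hc^j(F_K)\longrightarrow \ff_2[T_1,\dots,T_n]\]
such that $\varrho(1)=1$ and $\varrho(a_i\beta)=T_i\,\varrho(\beta)$ for all $i$ and all $\beta$ of degree at most $n-2$.
\end{prop}

\begin{proof}
For $K=K_0$ take the model $V_0=(\pp^N)^n$. The ring $H^*(V_0(\rr))$ is generated by $a_1,\dots,a_n$, with no relation in degrees up to $N$. So $\varrho_{V_0}$ gives the required map.

Suppose that $\varrho$ exists for $K$, and let $K'=K(q_c)$. Choose $W\to V$ as in Lemma~\ref{L:sphere}, for the field $F_K$ and with $V$ dominating $V_0$. For each $j<n$ choose a linear left inverse $\sigma$ of $H^j(V(\rr))\to H^j(W(\rr))$. A class on $W(\rr)$ of degree at most $n-2$ comes from $V(\rr)$, and so does its product with $a_i$. Hence $\sigma(a_i\beta)=a_i\sigma(\beta)$ for such classes $\beta$. The map $\varrho\circ\sigma\circ\varrho_W$ then has the required properties for $K'$.
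\end{proof}

For admissible $K$ we set
\[E_K=F_K(Y_1,\dots,Y_{t-1})\Big(\sqrt{-(d_1+Y_1^2+\dots+Y_{t-1}^2)}\Big).\]

\begin{prop}\label{P:anisotropic}
For every admissible $K$, the Pfister form $N\times\la1\ra$ is anisotropic over $E_K$.
\end{prop}

\begin{proof}
Let $d'=d_1+Y_1^2+\dots+Y_{t-1}^2$. If $N\times\la 1\ra$ were isotropic over $E_{K_0}$, then it would contain $\la1,d'\ra$ over $F_0(Y_1,\dots,Y_{t-1})$, by Proposition~\ref{P:facts}$(b)$. But $d'$ is not a sum of $N$ squares in that field, by Cassels's theorem \cite{Cas64}.

Assume now that the claim holds for $K$ and fails for $K'=K(q_c)$. We have $E_{K'}=E_K(q_c)$. By Proposition~\ref{P:facts}$(b)$, $q_c$ is a subform of $N\times\la1\ra$ over $E_K$. Cancelling $n\times\la1\ra$ gives $-c\in\sos{r}{E_K}$. Put $b=\lambda(c)\in\Hc^1(F_K)$. By Proposition~\ref{P:obstruction} we have $a_1^{R-t}(a_1+b)^r=0$.

As $c\in K$, the automorphism $\gamma$ fixes $b$, and it permutes the $a_i$ transitively. Hence
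\[\sum_{j=0}^r\binom rj\,a_i^{\,e-j}\,b^j=0\qquad\mbox{for all } i=1,\dots,n.\]
These relations have degree $e\leq n-1$, so we may apply the map $\varrho$ of Proposition~\ref{P:retraction}. We find that $T_1,\dots,T_n$ are roots of the polynomial
\[\sum_{j=0}^r\binom rj\,\varrho(b^j)\,T^{\,e-j}.\]
This polynomial is monic of degree $e<n$ over the domain $\ff_2[T_1,\dots,T_n]$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lower}]
Starting from $K_0$, let $K_{i+1}$ be the free compositum of the fields $K_i(q_c)$, where $c$ runs over the nonzero sums of squares in $K_i$. Set $K=\bigcup_iK_i$ and $F=K\otimes_{K_0}F_0$. By induction on $i$, every finite subset of $K$ lies in an admissible subfield. Hence $F$ is a real field of degree $n$ over $K$. Every form $q_c$ over $K$ is isotropic and $K$ is real, so $p(K)\leq n$.

The element $c_0=d_1\cdots d_n$ lies in $K_0$. It is a sum of squares in $K_0$: it is the norm of the sum of squares $d_1$, hence positive at every ordering of $K_0$. (At an ordering, real conjugates of $d_1$ are positive, and the others come in complex conjugate pairs.) For every admissible $K'$ we have $\lambda(c_0)=a_1+\dots+a_n$ in $\Hc^1(F_{K'})$, and
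\[\varrho\big(\lambda(c_0)^{n-1}\big)=(T_1+\dots+T_n)^{n-1}\neq0.\]
By Lemma~\ref{L:lambda}, $c_0\notin\sos{n-1}{F_{K'}}$. Thus $c_0\notin\sos{n-1}{K}$, and $p(K)=n$.

By Proposition~\ref{P:anisotropic}, $N\times\la1\ra$ is anisotropic over
\[E=F(Y_1,\dots,Y_{t-1})(Y_t),\qquad\mbox{where }\ Y_1^2+\dots+Y_t^2+d_1=0.\]
This equation shows that $d_1\notin\sos{N-t}{F}$. So \eqref{E:numbers} gives
\[p(K(X))\geq p(F)\geq N-t+1=n+\delta(n).\]

Finally let $n\geq3\cdot2^{k-1}$. Then $t=1$ and $E=F(\sqrt{-d_1})$. Anisotropy gives $s(E)\geq N$, and the shape of $d_1$ gives $s(E)\leq N+1$. Hence $s(E)=2^{k+1}$, and $p(K(X))>2^{k+1}$ by Theorem~\ref{T:Pfister}.
\end{proof}

\section{A norm lemma}\label{S:norm}

Let $H$ be an integrally closed domain containing $\qq$, with fraction field $K$. Let $M$ be a nonempty set of ring homomorphisms $H\to\rr$ which is compact for pointwise convergence. By the Stone--Weierstrass theorem, the elements of $H$ are dense among the continuous real functions on $M$.

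Let $A$ be a commutative $H$-algebra, integral over $H$, such that $K\otimes_HA$ is nonzero and of finite dimension over $K$. Let $Z$ be the space of ring homomorphisms $z:A\to\cc$ with $z|_H\in M$. By integrality every element of $A$ is bounded on $Z$, so $Z$ is compact. Complex conjugation $z\mapsto\bar z$ acts on $Z$. We assume that the fibres of $Z\to M$ are finite.

\begin{lem}\label{L:approx}
Every continuous function $\varphi:Z\to\cc$ with $\varphi(\bar z)=\overline{\varphi(z)}$ is a uniform limit of elements of $A$.
\end{lem}

\begin{proof}
Fix $\varepsilon>0$ and $m\in M$, and let $Z_m$ be the fibre over $m$. By linear independence of characters, the image of $A$ spans $\cc^{Z_m}$ over $\cc$. So its real span consists of all functions on $Z_m$ that commute with conjugation. The image is a $\qq$-vector space, hence dense in its real span. Thus some $x_m\in A$ is within $\varepsilon$ of $\varphi$ on $Z_m$. By compactness, the same holds over a neighbourhood of $m$.

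Choose a finite partition of unity $(\psi_i)$ on $M$ subordinate to these neighbourhoods. Then $\sum_i\psi_ix_{m_i}$ is within $\varepsilon$ of $\varphi$ on $Z$. It remains to approximate the $\psi_i$ by elements of $H$.
\end{proof}

We call a continuous map $\varphi$ from $Z$ to a sphere \emph{odd} if $\varphi(\bar z)=-\varphi(z)$.

\begin{lem}\label{L:norm}
Assume that there is an odd map $\varphi:Z\to S^{r-1}$. Then there is $c\in H$, strictly positive on $M$, such that $-c$ is a sum of $r+1$ squares in every residue field of $K\otimes_HA$.
\end{lem}

\begin{proof}
Let $\tau_1,\dots,\tau_d$ be all the $H$-algebra homomorphisms from $A$ to an algebraic closure $\overline K$ of $K$. Consider
\[\Phi(U_1,\dots,U_d)=\prod_{\epsilon\in\{\pm1\}^d}\Big(d-1-\sum_{i=1}^d\epsilon_i\sqrt{U_i}\Big).\]
This is a symmetric polynomial in $\zz[U_1,\dots,U_d]$. We have
\[\Phi(1,\dots,1)=\prod_{j=0}^d(2j-1)^{\binom dj}<0,\]
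because exactly one factor is negative. Choose $\eta>0$ such that $\Phi$ has negative real part whenever all $U_i\in\cc$ satisfy $|U_i-1|<\eta$.

By Lemma~\ref{L:approx}, the coordinates of $\sqrt{-1}\,\varphi$ can be approximated by elements $x_1,\dots,x_r\in A$. We choose them so that $u=-(x_1^2+\dots+x_r^2)$ is within $\eta$ of $1$ on $Z$. Set
\[c=-\Phi(\tau_1u,\dots,\tau_du).\]
This element is Galois invariant and integral over $H$, so $c\in H$. Each $m\in M$ extends to a homomorphism $\tilde m$ from the integral closure of $H$ in $\overline K$ to $\cc$. Then $\tilde m\circ\tau_i\in Z$ for all $i$, and so $m(c)>0$.

Consider now a residue field of $K\otimes_HA$. After renumbering, it is the field $L$ generated over $K$ by $\tau_1(A)$. Put
\[\Psi(T)=\prod_{\epsilon_2,\dots,\epsilon_d\in\{\pm1\}}\Big(T-\sum_{i=2}^d\epsilon_i\sqrt{\tau_iu}\Big).\]
The automorphisms of $\overline K/L$ permute $\tau_2,\dots,\tau_d$, so $\Psi\in L[T]$. Hence there are $\alpha,\beta\in L$ with
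\[-c=\Psi(d-1-\sqrt{\tau_1u})\,\Psi(d-1+\sqrt{\tau_1u})=\alpha^2-\beta^2\,\tau_1u.\]
The right-hand side equals $\alpha^2+\sum_{j=1}^r(\beta\,\tau_1x_j)^2$.
\end{proof}

\section{Levels of finite extensions}\label{S:upper}

Let $K$ be a real field. Its \emph{real holomorphy ring} $H$ consists of the elements $x$ such that $m+x$ and $m-x$ are sums of squares for some integer $m$. We use the following facts; see \cite{Bec82,Sch82}.
\begin{itemize}
\item The ring $H$ is a Pr\"ufer domain with fraction field $K$. It contains the coordinates of every vector $g$ over $K$ with $|g|^2=1$.
\item The space $M(K)$ of all ring homomorphisms $H\to\rr$ is compact and nonempty. It is the space of real places of $K$.
\item An element of $H$ which is strictly positive on $M(K)$ is a sum of squares in $K$.
\end{itemize}

We also need three facts on the covering dimension of compact metrizable spaces.
\begin{itemize}
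\item One has $\dim M\leq n$ if every continuous map $M\to\rr^{n+1}$ is a uniform limit of continuous maps avoiding $0$ \cite[Chap.~VI]{HW41}.
\item If there is a continuous map $M'\to M$ with finite fibres, then $\dim M'\leq\dim M$ \cite[Chap.~VI]{HW41}.
\item If $\dim M\leq n$, then every finite open cover has an open refinement consisting of $n+1$ families of pairwise disjoint sets \cite{Ost71}.
\end{itemize}

\begin{prop}\label{P:dim}
If $K$ is a countable real field, then $\dim M(K)\leq p(K)$.
\end{prop}

\begin{proof}
The space $M(K)$ is metrizable, as $H$ is countable. Let $n=p(K)<\infty$. Every continuous map $M(K)\to\rr^{n+1}$ is a uniform limit of nonzero vectors $f\in H^{n+1}$, so it suffices to approximate such a vector.

As $|f|^2\in\sos nK$, there is $f'\in K^{n+1}$ with last coordinate $0$ and $|f'|^2=|f|^2\neq 0$. By Witt's theorem, some isometry of $(n+1)\times\la1\ra$ sends $f'$ to $f$. Let $g$ be the image of the last basis vector. Then $|g|^2=1$ and $f\cdot g=0$, and so $g\in H^{n+1}$. For rational $\varepsilon>0$ we obtain $|f+\varepsilon g|^2=|f|^2+\varepsilon^2$. Hence $f+\varepsilon g$ has no zero on $M(K)$, and it is $\varepsilon$-close to $f$.
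\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:upper}]
We may assume that $n=p(K)<\infty$. Write $L=K(\theta)$ and $-1=\sum_jg_j(\theta)^2$ with $g_j\in K[X]$. There is a countable subfield $K'\subseteq K$ with $p(K')\leq n$ which contains the coefficients of the $g_j$ and of the minimal polynomial of $\theta$. Then $K'(\theta)$ is nonreal and $s(L)\leq s(K'(\theta))$. So we may assume that $K$ is countable.

Let $A$ be the integral closure of $H$ in $L$, and define $Z$ as in Section~\ref{S:norm}, with $M=M(K)$. The space $Z$ is compact and metrizable. Each element of $A$ satisfies a monic equation of degree $[L:K]$ over $H$, so it takes at most $[L:K]$ values on a fibre of $Z\to M$. Any finite subset of a fibre is separated by a single element of $A$, because a $\qq$-vector space is not a finite union of proper subspaces. Hence the fibres are finite.

Conjugation acts freely on $Z$. Indeed, $A$ is a Pr\"ufer domain, being the integral closure of one in a finite extension. If $z(A)\subseteq\rr$, then the localisation of $A$ at $\ker z$ is a valuation ring of $L$ with real residue field. This is impossible, since $L$ is nonreal.

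The quotient $Z'$ of $Z$ by conjugation maps to $M$ with finite fibres. So $\dim Z'\leq n$, by Proposition~\ref{P:dim}. Therefore $Z'$ is covered by open sets $W_0,\dots,W_n$, over each of which the double cover $Z\to Z'$ is trivial. On the preimage of $W_j$, choose a continuous function $\epsilon_j$ with values $\pm1$ which changes sign under conjugation. Let $(\psi_j)$ be a partition of unity subordinate to $(W_j)$. Normalising $(\psi_0\epsilon_0,\dots,\psi_n\epsilon_n)$ gives an odd map $Z\to S^n$.

Lemma~\ref{L:norm} now yields a nonzero sum of squares $c\in K$ with $-c\in\sos{n+2}{L}$. Since $c\in\sos nK$, the form $(2n+2)\times\la1\ra$ is isotropic over $L$. So $s(L)\leq 2n+1$, and as $s(L)$ is a power of $2$, we get $s(L)\leq 2n$.

If $2^k\leq n<2^{k+1}$, then all these levels are at most $2^{k+1}$. Theorem~\ref{T:Pfister} gives $p(K(X))\leq 2^{k+2}\leq 4n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:exact}]
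The last paragraph of the preceding proof gives the upper bounds $2^{k+1}$ in $(a)$ and $2^{k+2}$ in $(b)$. The field from Theorem~\ref{T:lower} attains the first, and it satisfies $p(K(X))>2^{k+1}$.
\end{proof}

\section{Positive functions on a torus}\label{S:torus}

Let $H_n$ be the ring of functions in $\rr(X_1,\dots,X_n)$ which are regular at every point of $\pp^1(\rr)^n$. It is an intersection of regular local rings, hence integrally closed, and its fraction field is $\rr(X_1,\dots,X_n)$. We identify $\pp^1(\rr)^n$ with the compact set of evaluation maps $H_n\to\rr$.

\begin{proof}[Proof of Theorem~\ref{T:torus}]
We argue by induction on $n$. The case $n=1$ is classical. Let $n\geq2$, and put $H=H_{n-1}$, $K=\rr(X_1,\dots,X_{n-1})$, $M=\pp^1(\rr)^{n-1}$ and $X=X_n$.

Write $f=G/G'$ with coprime multihomogeneous forms of the same multidegree $(e_1,\dots,e_n)$. Then $GG'$ is strictly positive on $\pp^1(\rr)^n$. We dehomogenise $GG'$ and divide it by $\prod_{j<n}(1+X_j^2)^{e_j}$. The result is a polynomial $g\in H[X]$. Its leading coefficient $a$ is strictly positive on $M$, hence a unit of $H$. At each $m\in M$, the polynomial $g$ specialises to a polynomial without real roots. Moreover $f/g$ is a sum of two squares. A product of a sum of $2n$ squares and a sum of two squares is a sum of $2n$ squares, so it suffices to treat $g$.

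Let $h=(X^2+a)\,g/a$ and $A=H[X]/(h)$. The space $Z$ consists of the pairs $(m,\theta)$, where $\theta\in\cc$ is a root of the specialisation of $h$ at $m$. No such root is real, so the sign of $\mathrm{Im}\,\theta$ is an odd map $Z\to S^0$. By Lemma~\ref{L:norm} there is $c\in H$, strictly positive on $M$, such that $-c$ is a sum of two squares modulo each irreducible factor of $h$ in $K[X]$.

The Pfister form $\pi=\la1,1,c,c\ra$ is therefore isotropic modulo each of these factors. By Proposition~\ref{P:facts}$(a)$ and $(c)$, it represents both $g/a$ and $X^2+a$ over $K(X)$. By $(d)$ it represents $a$, and hence also $g$. Thus
\[g=\alpha+c\beta\qquad\mbox{with }\ \alpha,\beta\in\sos2{K(X)}.\]
By induction $c\in\sos{2n-2}K$. So $c\beta\in\sos{2n-2}{K(X)}$, and $g\in\sos{2n}{K(X)}$.
\end{proof}

\section{Open questions}\label{S:questions}

Let $k\geq2$ and $2^k\leq n<3\cdot2^{k-1}$. By Theorems~\ref{T:lower} and~\ref{T:upper}, the largest level of a nonreal finite extension of a real field with $p(K)\leq n$ is $2^k$ or $2^{k+1}$. Our method does not decide between them. To preserve the level $2^{k+1}$ we would need Proposition~\ref{P:obstruction} with $t=1$ and $R=2^k$. The resulting relation has degree at least $n$, and Proposition~\ref{P:retraction} does not reach that far.

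\begin{qu}
Does $p(K)<3\cdot2^{k-1}$, with $k\geq 2$, imply $s(L)\leq2^k$ for all nonreal finite extensions $L$ of a real field $K$?
\end{qu}

\begin{qu}
What is the infimum of the constants $C$ such that $p(K(X))\leq C\,p(K)$ for all real fields $K$ with $p(K)$ sufficiently large?
\end{qu}

We have shown that this infimum lies between $4/3$ and $4$. Finally, the proof of Theorem~\ref{T:torus} uses strict positivity to separate the roots in the upper half-plane from their conjugates, and it does not apply to functions with real zeros.

\begin{qu}
Is $p(\rr(X_1,\dots,X_n))\leq 2n$ for all $n\geq1$?
\end{qu}

\end{document}
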